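\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\C}{{\mathcal{C}}}
\newcommand{\E}{{\mathcal{E}}}
\newcommand{\LL}{{\mathcal{L}}}
\newcommand{\RR}{{\mathcal{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Ex}{{\mathbb{E}}}
\newcommand{\Prob}{{\mathbb{P}}}
\newcommand{\eps}{\varepsilon}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dfc}{def}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Exponential decay for the Ablowitz-Ladik system]{Exponential decay of time correlations for the Ablowitz-Ladik system in thermal equilibrium}
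\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lax pairs of \cite{N} linearize the defocusing Ablowitz-Ladik
hierarchy in terms of the spectral measure of a CMV matrix. By
moving this measure off the unit circle, we prove that the field
correlations of the infinite lattice decay exponentially in space
and time. This holds at every temperature, in every polynomial
generalized Gibbs ensemble, and for every flow generated by a
nonconstant trigonometric polynomial of the Lax matrix.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the speed at which a nonlinear wave field in
thermal equilibrium forgets its initial value. The field we consider
solves the defocusing Ablowitz-Ladik (AL) equation \cite{AL}, the
integrable lattice version of the cubic nonlinear Schr\"odinger
equation. After removing a uniform rotation, it is
\begin{equation}\label{AL}
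-i\dot\alpha_n=\rho_n^2(\alpha_{n+1}+\alpha_{n-1}),\qquad
\rho_n^2=1-|\alpha_n|^2,\qquad n\in\Z,
\end{equation}
with $\alpha_n$ in the unit disk $\mathbb D$. Its thermal states are
the Gibbs measures given formally by
$$
\exp\Big(2\beta\sum_n\Re(\alpha_n\bar\alpha_{n+1})\Big)
\prod_n\rho_n^{2\nu-2}\,d^2\alpha_n,\qquad\beta\in\R,\quad\nu>0.
$$
We will show that in each of them there are $C,c>0$ with
\begin{equation}\label{goal}
\big|\Ex\big[\alpha_n(t)\,\overline{\alpha_0(0)}\big]\big|
\leq Ce^{-c(|n|+|t|)}\qquad\text{for all }n\in\Z,\ t\in\R.
\end{equation}
Only the initial data are random, and no parameter is assumed small.
For $|n|\gg|t|$ the bound follows from finite speed of propagation.
Its content lies inside the light cone, for instance at $n=0$. Two
examples show that any proof must use both the nonlinearity and the
phase of the observable.

\bigskip

\noindent{\bf Example 1} (The linear lattice). Replace $\rho_n^2$ by
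$1$ in \eqref{AL} and take independent, identically distributed
data of mean zero. The correlation is then
$i^nJ_n(2t)\,\Ex|\alpha_0|^2$, where $J_n$ is the Bessel function.
Its maximum over $n$ is of order $|t|^{-1/3}$.

\bigskip

\noindent{\bf Example 2} (Conserved densities). Consider \eqref{AL}
with $\beta=0$ and let $e_n=\Re(\alpha_n\bar\alpha_{n+1})$. By
conservation of energy, $\sum_n\Ex[e_n(t)e_0(0)]$ is a positive
constant. Only $O(|t|)$ terms contribute appreciably, so the largest
of them is at least $c/|t|$.

\bigskip

Let us describe the earlier work. Nenciu and Simon
\cite[Section~11.11]{Simon} identified the $\alpha_n$ with the
Verblunsky coefficients of orthogonal polynomials on the unit
circle, and Nenciu \cite{N} found Lax pairs for the whole hierarchy
in terms of the CMV matrices of \cite{CMV}. Killip and Nenciu
computed the Liouville measure \cite{KN1} and the flows \cite{KN2}
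of the finite system in spectral variables. The static properties of
the Gibbs measures were studied by Spohn \cite{Spohn}, Grava and
Mazzuca \cite{GM}, and Mazzuca and Memin \cite{MM}.

Much less is known about time correlations in infinite nonlinear
Hamiltonian systems; see the discussions in \cite{LS} and
\cite{BCM}. For a discrete nonlinear Schr\"odinger equation in
dimension at least four, Lukkarinen and Spohn \cite{LS} obtained
exponential damping of the field correlation in the limit of
vanishing coupling, on a bounded interval of kinetic time. For the
Toda lattice, in a range of thermal states, Aggarwal and Nicoletti
\cite{AN} proved that correlations of conserved densities are of
order $1/t$ in the sense of distributions, with the profile
predicted by generalized hydrodynamics. Mixing of the KdV flow with
white noise data is proved in \cite{KdV}. Order parameters such as
$\alpha_n$ are expected to decorrelate exponentially along every
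ray. For the quantum XX chain, which reduces to free fermions, this
was found by Its, Izergin, Korepin, and Slavnov \cite{IIKS}. For
interacting systems it is a prediction of the ballistic fluctuation
theory of Doyon and Myers \cite{DoM}; see also \cite{DD}. We are not
aware of an earlier proof of a bound like \eqref{goal} for a
nonlinear, translation invariant Hamiltonian lattice.

The idea of the proof is as follows. Roughly speaking, the phase of
$\alpha_n$ is determined by the product of the eigenvalues of the
Lax matrix whose eigenvectors lie to the left of $n$. The
correlation is therefore an oscillatory integral over the
eigenvalues that pass between $(0,0)$ and $(n,t)$, and there are of
order $|t|$ of these. We push them off the unit circle, in the
spirit of the complex translations of McBryan and Spencer
\cite{MS}. The difficulty comes from the eigenvectors that travel
from one observation point to the other. They scatter off all the
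displaced eigenvalues, and so acquire an imaginary shift of order
$|t|$, while the integrand is analytic only in a strip of width of
order one. The main step is to find a deformation for which this
shift cancels but the gain in the phase does not.

The results are stated in Section~\ref{Main}.
Section~\ref{Spectral} rewrites the finite system in spectral
variables, Section~\ref{Deform} constructs the deformation, and
Section~\ref{ProofF} uses it to prove the finite volume estimate. We
pass to the infinite lattice in Section~\ref{Infinite}. A law of
large numbers needed along the way is proved in Appendix~\ref{Comp},
and the facts we quote are collected in Appendix~\ref{Back}.

\section{The Main Results}\label{Main}

Let $\T=\R/2\pi\Z$, and let $\E$ be the extended CMV matrix of
$\{\alpha_n\}_{n\in\Z}$. If $f$ is a real trigonometric polynomial,
$f(\E)$ is obtained by replacing $e^{ik\theta}$ with $\E^k$. The
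flows of the hierarchy are
\begin{equation}\label{flow}
\dot\alpha_n=-i\rho_n^2\sum_{j\in\Z}
\frac{\partial f(\E)_{jj}}{\partial\bar\alpha_n}.
\end{equation}
They are generated by the real linear combinations of the
Hamiltonians $\Re K_k$ and $\Im K_k$, $k\geq1$, of \cite{N}. The
choice $f=2\cos\theta$ gives \eqref{AL}.

Given a second real trigonometric polynomial $W$ and $\nu>0$, the
\emph{generalized Gibbs ensemble} $\Prob$ is the Gibbs measure on
$\mathbb D^{\Z}$ with formal density
\begin{equation}\label{GGE}
\exp\Big(-\sum_jW(\E)_{jj}\Big)\prod_j\rho_j^{2\nu-2}\,d^2\alpha_j.
\end{equation}
The thermal states correspond to $W=2\beta\cos\theta$. Throughout,
we fix $W$, $\nu$, and a \emph{nonconstant} $f$. Constants may
depend on them.

A \emph{monomial of range $R$} is a product
$F=\prod_{|j|\leq R}\alpha_j^{k_j}\bar\alpha_j^{l_j}$. Its degree is
$\sum(k_j+l_j)$ and its \emph{charge} is $\sum(k_j-l_j)$. For any
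function $F$ of $\alpha_{-R},\ldots,\alpha_R$ we write $F(n,t)$ for
its value at $\alpha_{n-R}(t),\ldots,\alpha_{n+R}(t)$.

\begin{theorem}\label{TInf}
For every $R$ there are $C,c>0$ with the following property. If
$F_0$ and $F_1$ are monomials of range $R$ and $F_1$ has nonzero
charge, then
$$
\big|\Ex\big[F_1(n,t)\,\overline{F_0(0,0)}\big]\big|
\leq C\,3^{\deg F_0+\deg F_1}\,e^{-c(|n|+|t|)}
$$
for all $n\in\Z$ and $t\in\R$. In particular, \eqref{goal} holds.
\end{theorem}

Example~2 shows that the condition on the charge cannot be dropped.
We record two consequences.

\begin{coro}\label{CSmooth}
Let $F_0$ and $F_1$ be functions on a neighborhood of
$\overline{\mathbb D}^{2R+1}$, and suppose that
$\int_\T F_1(e^{i\phi}\alpha)\,d\phi=0$ on
$\overline{\mathbb D}^{2R+1}$. If both are $C^k$, their correlation
is $O((1+|n|+|t|)^{-k})$. If both are real analytic, it decays
exponentially in $|n|+|t|$.
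\end{coro}

\begin{coro}\label{CSpec}
The space-time Fourier transform
$$
\sum_{n\in\Z}\int_\R e^{-ikn-iEt}\,
\Ex\big[\alpha_n(t)\overline{\alpha_0(0)}\big]\,dt
$$
is holomorphic for $|\Im k|,|\Im E|<c$. The spectral measure of the
stationary process $\alpha_0(t)$ is absolutely continuous, its
density is real analytic, and its support is all of $\R$.
\end{coro}

In Example~1 this Fourier transform is a measure on the curve
$E=2\cos k$. So the nonlinearity, however weak, removes every
singularity from the spectrum of the field, although the system is
integrable.

Theorem~\ref{TInf} is deduced from a statement about finite chains.
Let $\C$ be the $N\times N$ CMV matrix with coefficients
$\alpha_0,\ldots,\alpha_{N-2}\in\mathbb D$ and
$\alpha_{N-1}=e^{i\phi}$. The finite flow is \eqref{flow} with
$\Tr f(\C)$ as Hamiltonian and $\phi$ fixed. The initial data have
the law
\begin{equation}\label{PN}
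d\Prob_N\propto e^{-\Tr W(\C)}\,d\phi
\prod_{j=0}^{N-2}\rho_j^{2\nu-2}\,d^2\alpha_j.
\end{equation}

\begin{theorem}\label{TFin}
There is $\tau_0>0$ such that for every $R$ and every
$0<|\tau|\leq\tau_0$ one can find $\delta,c>0$ and $N_0$ for which
$$
\big|\Ex_N\big[F_1(m_1,t)\,\overline{F_0(m_0,0)}\big]\big|
\leq3^{\deg F_0+\deg F_1}e^{-cN}
$$
whenever $N\geq N_0$, $|t/N-\tau|<\delta$,
$m_0,m_1\in[N/4,3N/4]$, and $F_0,F_1$ are monomials of range $R$
with the same nonzero charge.
\end{theorem}

\begin{remark}
The proof uses compactness and does not identify the optimal rate
$c$. We do not prove a matching lower bound.
\end{remark}

\section{The Finite Case: Spectral Variables}\label{Spectral}

Multiply the spectral measure of $\C$ by an independent random
variable with density $Z^{\nu-1}e^{-Z}/\Gamma(\nu)$, label its atoms
at random, and write the result as
$$
\sum_{j=1}^Ne^{-Ny_j}\delta_{\theta_j}.
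$$
We call $\omega=(\theta_j,y_j)_{j=1}^N\in(\T\times\R)^N$ the
\emph{configuration}. Set $V=-f'$ and
$$
G(\theta)=\log\big(4\sin^2\tfrac\theta2\big)
=-\sum_{k\neq0}\frac{e^{ik\theta}}{|k|}.
$$
For $A\subset\{1,\ldots,N\}$, let
$[A]=\sum_{j\in A}\delta_{\theta_j}$ and
$$
H_t(A)=\sum_{j\in A}\big(tV(\theta_j)-Ny_j\big)
+\sum_{j,k\in A,\ j<k}G(\theta_j-\theta_k).
$$
We denote by $\langle\cdot\rangle_{m,t}$ the average over sets $A$
of $m$ elements with weights $e^{H_t(A)}$, and by $Z_{m,t}$ the sum
of these weights. By \eqref{evol} and \eqref{Heine}, the solution of
the finite system is
\begin{equation}\label{sol}
\begin{aligned}
\alpha_{m-1}(t)&=(-1)^{m-1}\big\langle e^{-i\sum_A\theta_j}\big\rangle_{m,t},\\
\bar\alpha_{m-1}(t)&=(-1)^{m-1}\big\langle e^{i\sum_A\theta_j}\big\rangle_{m,t}.
\end{aligned}
\end{equation}
Also $\prod_{j\leq N-2}\rho_j^2=1/(ZY)$ at time zero, where
$$
Z=Z_{1,0}=\sum_je^{-Ny_j},\qquad
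Y=\frac{Z_{N-1,0}}{Z_{N,0}}
=\sum_je^{Ny_j-\sum_{k\neq j}G(\theta_j-\theta_k)}.
$$
So \eqref{Jac} shows that $\omega$ has the density
\begin{equation}\label{dens}
p_N(\omega)=\frac{N^N}{N!\,\mathcal Z_N}\,
e^{-\sum_jW(\theta_j)}\,e^{-Z}\,Y^{-\nu},
\end{equation}
where $\mathcal Z_N$ is $2^{N-1}\Gamma(\nu)$ times the total mass of
the right side of \eqref{PN}.

Our first lemma holds for every configuration. Bounds of this kind
are familiar for orthogonal polynomial ensembles; compare \cite{BD}.
For a measure $\mu$ on $\T$, put
$\|\mu\|_{-2}^2=\sum_k(1+k^2)^{-2}|\int e^{ik\theta}d\mu|^2$.

\begin{lemma}\label{LDet}
Write $\langle\cdot\rangle=\langle\cdot\rangle_{m,t}$.
\begin{enumerate}
\item There is an absolute constant $c_*>0$ such that
$$\big\langle\exp\big(c_*\|[A]-\langle[A]\rangle\|_{-2}^2\big)\big\rangle\leq2.$$
\item $\langle[A]\rangle_{m+1,t}-\langle[A]\rangle_{m,t}$ is a
probability measure.
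\item If $S$ is a fixed set of indices and $X$ is $|S\cap A|$ or
$|S\setminus A|$, then
$\langle e^{sX}\rangle\leq\exp(e^s\langle X\rangle)$ for $s\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy-Binet formula, $A$ is a determinantal process. Its
kernel is the orthogonal projection $\Pi$ in $\mathbb C^N$ onto the
span of the vectors
$(e^{(tV(\theta_j)-Ny_j)/2}e^{il\theta_j})_j$, $0\leq l<m$. The
complement of $A$ is determinantal with kernel $1-\Pi$. The
projections increase with $m$, which gives (2). Part (3) is the
inequality $\det(1+K)\leq e^{\Tr K}$ for $K\geq0$.

Let $\phi$ be $\cos k\theta$ or $\sin k\theta$, $k\geq1$, and let
$X$ be $\sum_A\phi(\theta_j)$ minus its mean. Then
$\langle X^2\rangle=\|(1-\Pi)\phi\Pi\|_{\rm HS}^2\leq k$, because
$(1-\Pi)e^{\pm ik\theta}\Pi$ is a contraction of rank at most $k$.
Tilting by $e^{sX}$ only changes the $y_j$, so the second derivative
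of $\log\langle e^{sX}\rangle$ is at most $k$ for all real $s$.
Hence $\langle e^{sX}\rangle\leq e^{ks^2/2}$, and a Gaussian average
over $s$ gives $\langle e^{X^2/4k}\rangle\leq\sqrt2$. Since
$\sum k(1+k^2)^{-2}<\infty$, Jensen's inequality yields (1).
\end{proof}

Next we describe a typical configuration. Let
$\pi_N=N^{-1}\sum_j\delta_{(\theta_j,y_j)}$, and let $\varrho_N$ be
its marginal on $\T$. The density of states $\varrho$ is defined by
$\int e^{ik\theta}d\varrho=\Ex(\E^k)_{00}$. Put
$$
\ell=-\Ex\log\rho_0^2,\qquad\lambda=G*\varrho+\ell.
$$
We identify absolutely continuous measures with their densities. A
sequence of events is \emph{exponentially likely} if the complements
have probability $O(e^{-cN})$ for some $c>0$.

\begin{prop}\label{PLLN}
The density $\varrho$ is bounded, and $\lambda$ is continuous and
strictly positive. Set
$$
g=\varrho/\lambda,\qquad\RR=\{(\theta,y):0<y<\lambda(\theta)\},
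\qquad d\pi=g(\theta)1_\RR\,d\theta\,dy.
$$
For every $\delta>0$ and $\phi\in C_0(\T\times\R)$, the following
are exponentially likely:
\begin{gather}
\Big|\int\phi\,d(\pi_N-\pi)\Big|<\delta,\label{T1}\\
|\log Z|<\delta N,\qquad|\log Y-N\ell|<\delta N,\label{T2}\\
\max_j\Big|\frac1N\sum_{k\neq j}G(\theta_j-\theta_k)
-G*\varrho(\theta_j)\Big|<\delta.\label{T3}
\end{gather}
Moreover, for every $a\in C^1(\T)$,
\begin{equation}\label{loop}
\int(a'-W'a)\,d\varrho+\iint\big(a(\theta)-a(\theta')\big)
\cot\tfrac{\theta-\theta'}2\,g(\theta)\,d\theta\,d\varrho(\theta')=0.
\end{equation}
\end{prop}

The proof is in Appendix~\ref{Comp}. Fix functions
$\phi_1,\phi_2,\ldots\in C_c^\infty$ that are dense in
$C_0(\T\times\R)$. Let $\Omega_\delta$ be the open set of
configurations that obey \eqref{T2}, \eqref{T3}, and \eqref{T1} for
all $\phi_l$ with $l\leq1/\delta$. It is exponentially likely. On it
the $y_j$ are bounded and the $\theta_j$ are at distance at least
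$e^{-CN}$ from each other.

On $\Omega_\delta$ the random set $A$ consists essentially of the
points below a curve, which we now define. Let $|\partial|$ be the
Fourier multiplier $|k|$, so that
\begin{equation}\label{DG}
|\partial|(G*\mu)=\mu(\T)-2\pi\mu.
\end{equation}
As $g$ is bounded, nonnegative, and not zero, the Lax-Milgram lemma
gives a real $v\in H^{1/2}(\T)$ with
$(|\partial|+2\pi g)v=|\partial|V$. Then
\begin{equation}\label{dress}
\int gv\,d\theta=0,\qquad v=V+G*(gv)+\text{const},
\end{equation}
and $v$ is continuous because $G,gv\in L^2$. (This is the dressing
equation of generalized hydrodynamics; see \cite{Spohn}.) Choose
$\tau_0>0$ with $\tau_0\|v\|_\infty<\frac14\min\lambda$. For
$x\in[\frac14,\frac34]$ and $|\tau|\leq\tau_0$, the function
$h=h_{x,\tau}=x\lambda+\tau v$ obeys
\begin{equation}\label{heq}
0<h<\lambda,\qquad\int gh\,d\theta=x,\qquad
h=\tau V+G*(gh)+\text{const}.
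\end{equation}
Given $r>0$, call $j$ a \emph{defect} of $A$ if $j\notin A$ and
$y_j<h(\theta_j)-r$, or if $j\in A$ and $y_j>h(\theta_j)+r$. Let
$\dfc(A)$ be the number of defects.

\begin{lemma}\label{LFreeze}
Given $x$, $\tau$, and $r$, there is $\gamma>0$ such that
$$\langle\dfc(A)\rangle_{m,t}\leq N^3e^{-\gamma N}$$ whenever
$\omega\in\Omega_\gamma$ and $1/N$, $|m/N-x|$, and $|t/N-\tau|$ are
at most $\gamma$.
\end{lemma}

\begin{proof}
The argument is variational, as in \cite{LaxL,DM}. Call $A$ stable
if no exchange of an element of $A$ with one outside $A$ increases
$H_t$ by more than $\gamma N$. A set can be reached by at most $N^2$
exchanges, so the unstable sets have total probability at most
$N^2e^{-\gamma N}$. It suffices to show that stable sets have no
defects when $\gamma$ is small.

If not, there is a sequence of counterexamples with $\gamma\to0$.
Along it $\pi_N\to\pi$, and we may assume that
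$N^{-1}[A]\to\kappa$, where $\kappa\leq\varrho$ has mass $x$. We
claim that, uniformly in $1\leq j\leq N$,
\begin{equation}\label{pot}
\frac1N\sum_{k\in A\setminus\{j\}}G(\theta_j-\theta_k)
=G*\kappa(\theta_j)+o(1).
\end{equation}
The upper bound follows by replacing $G$ with the continuous
function $\max(G,-M)$ and letting $M\to\infty$, since $\kappa$ is
bounded. The same upper bound holds for the complement of $A$, and
subtracting it from \eqref{T3} gives the lower bound. The claim
remains true if any one element is removed from each $A$.

Let $u=\tau V+G*\kappa$. By \eqref{pot} and stability,
$$
\max_{j\in A}\big(y_j-u(\theta_j)\big)\leq
\min_{k\notin A}\big(y_k-u(\theta_k)\big)+o(1).
$$
So, along a subsequence, there is a function
$\tilde h=u+\text{const}$ such that $A$ lies below $\tilde h+o(1)$
and its complement lies above $\tilde h-o(1)$. Thus $\kappa=gh^*$
with $h^*=\min(\max(\tilde h,0),\lambda)$. The measure
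$\mu=\kappa-gh$ has mass zero, and \eqref{heq} gives
$$
0\leq\int(\tilde h-h)(h^*-h)g\,d\theta
=\iint G(\theta-\theta')\,d\mu(\theta)\,d\mu(\theta').
$$
The Fourier coefficients of $G$ with $k\neq0$ are negative, so
$\mu=0$. Hence $\tilde h-h$ is constant, and $h^*=h$ almost
everywhere on $\{g>0\}$. As $0<h<\lambda$, the constant is zero.
Then $A$ eventually has no defects, a contradiction.
\end{proof}

Since $r$ is arbitrary, the lemma also shows that
\begin{equation}\label{mean}
N^{-1}\langle[A]\rangle_{m,t}\to gh\quad\text{weakly}
\end{equation}
when $\omega\in\Omega_\delta$, $\delta\to0$, $N\to\infty$,
$m/N\to x$, and $t/N\to\tau$.

\section{The Finite Case: Deforming the Spectrum}\label{Deform}

Fix $x_0,x_1\in[\frac14,\frac34]$ and $0<|\tau|\leq\tau_0$. Put
$$
h_0=h_{x_0,0},\qquad h_1=h_{x_1,\tau},\qquad\sigma_*=g\,(h_1-h_0).
$$
The signed measure $\sigma_*$ counts the eigenvalues that pass
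between the two observation points. It is not zero. Otherwise
$x_0=x_1$ and $gv=0$, so by \eqref{dress} the nonconstant
trigonometric polynomial $V$ would be constant on a set of positive
measure. We can therefore choose open arcs $I$ and $I'$, with
$\bar I\subset I'$ and $\overline{I'}\neq\T$, such that
$$
\sigma_*(I)\neq0,\qquad h_1\neq h_0\ \text{everywhere on }\overline{I'}.
$$
Let $J=\T\setminus I$. All intersections of the two curves lie over
$J$.

From now on $H^k$ denotes the complex Sobolev space on $\T$. For a
small $a\in H^6$, let $\psi(\theta)=\theta+a(\theta)$ and
$$
Q_a(\theta,\theta')=2\log
\frac{\sin\frac12(\psi(\theta)-\psi(\theta'))}{\sin\frac12(\theta-\theta')}.
$$
This is the change in $G(\theta-\theta')$ under $\psi$. The map
$a\mapsto Q_a$ is holomorphic from a ball in $C^{k+1}(\T)$ to
$C^k(\T^2)$. In particular $\|Q_a\|_{C^4}\leq C\|a\|_{H^6}$. For a
real measure $\sigma$ and $\tau'\in\R$, define
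$$
B(a;\sigma,\tau')(\theta)=\tau'\big(V(\psi(\theta))-V(\theta)\big)
+\int Q_a(\theta,\theta')\,d\sigma(\theta').
$$
Its derivative with respect to $a$ is the operator
$$
Lu(\theta)=\tau'V'(\psi(\theta))u(\theta)
+\int\big(u(\theta)-u(\theta')\big)
\cot\tfrac{\psi(\theta)-\psi(\theta')}2\,d\sigma(\theta').
$$
We want $B$ to vanish on $J$, up to $O(1/N)$, while
$\Im\int a\,d\sigma$ is negative and of order one. The measure
$\sigma$ will be close to $\sigma_*$ only in the weak sense. The
next lemma solves the linearized problem under this assumption.

\begin{lemma}\label{LKey}
There are $\eps_0,C_1>0$ and a weakly open neighborhood $\mathcal N$
of $\sigma_*$ with the following property. If
$\|a\|_{H^6}<\eps_0$, $|\tau'-\tau|<\eps_0$, and
$\sigma\in\mathcal N$ has total variation less than $6$, then there
is $u\in H^6$ with
$$
Lu=0\ \text{on }J,\qquad\int u\,d\sigma=1,\qquad\|u\|_{H^6}\leq C_1.
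$$
\end{lemma}

\begin{proof}
By duality, the norm of $\sigma$ as a functional on
$\{u\in H^6:Lu|_J=0\}$ is the infimum of
$\|L^*\xi-\sigma\|_{(H^6)^*}$ over complex measures $\xi$ on $J$. So
if the lemma fails, there are $a_n\to0$, $\tau_n\to\tau$,
$\sigma_n\to\sigma_*$ weakly, and measures $\xi_n$ on $J$ such that
\begin{equation}\label{dual}
\Big|\int L_nu\,d\xi_n-\int u\,d\sigma_n\Big|\leq o(1)\|u\|_{H^6}.
\end{equation}
No bound on $\xi_n$ is available.

We work on the cylinder $\mathbb C/2\pi\Z$, completed to a sphere by
the points $\pm i\infty$. Let
$d_n(\zeta)=\min(1,\dist(\zeta,\psi_n(\T)))$. For $\zeta$ off the
curve $\psi_n(\T)$, the function
$u_\zeta(\theta)=\cot\frac12(\zeta-\psi_n(\theta))$ obeys
$\|u_\zeta\|_{H^6}\leq Cd_n(\zeta)^{-7}$ and
$$
\big(u_\zeta(\theta)-u_\zeta(\theta')\big)
\cot\tfrac{\psi_n(\theta)-\psi_n(\theta')}2
=1+u_\zeta(\theta)u_\zeta(\theta').
$$
Define
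$$
\Phi_n(\zeta)=\int u_\zeta\,d\xi_n-1,\qquad
\Psi_n(\zeta)=\int u_\zeta\,d\sigma_n+\tau_nV'(\zeta).
$$
With $u=u_\zeta$, inequality \eqref{dual} becomes
\begin{equation}\label{prod}
|\Phi_n\Psi_n+P_n|\leq o(1)\,d_n^{-7},
\end{equation}
where
$$
P_n(\zeta)=\tau_nV'(\zeta)+\sigma_n(\T)\xi_n(J)
+\tau_n\int\big(V'\circ\psi_n-V'(\zeta)\big)u_\zeta\,d\xi_n
$$
is a trigonometric polynomial of degree at most $d=\deg V$. The
function $\Phi_n$ is holomorphic on the sphere minus $\psi_n(J)$,
and $\Phi_n(i\infty)+\Phi_n(-i\infty)=-2$. After dividing $\Phi_n$
and $P_n$ by a number which is at least $2$, we retain \eqref{prod}
and have
\begin{equation}\label{norm}
|\Phi_n(i\infty)|+|\Phi_n(-i\infty)|+\|P_n\|_{L^2(\T)}=1.
\end{equation}

Off the real axis, $\Psi_n$ converges locally uniformly to
$$\Psi(\zeta)=\int\cot\tfrac12(\zeta-\theta)\,d\sigma_*(\theta)+\tau V'(\zeta).$$
The jump of $\Psi$ across $\T$ is $-4\pi i\sigma_*$, and
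$\Psi(\bar\zeta)=\overline{\Psi(\zeta)}$. So $\Psi$ does not vanish
identically on either side. We claim that
\begin{equation}\label{logint}
\sup_n\int_{|\Im\zeta|<1}\log^+\frac1{|\Psi_n|}\,d^2\zeta<\infty,
\end{equation}
after discarding finitely many $n$.

Consider the part above the curve; the other is symmetric. The map
$z=e^{i\zeta}$ takes it to a domain $U_n$ whose boundary tends to
the unit circle in $C^2$. Let $\varphi_n:\mathbb D\to U_n$ be
conformal, with $\varphi_n(0)=0$ and $\varphi_n'(0)>0$. It tends to
the identity locally uniformly. By Koebe's theorems,
$$
\dist(\varphi_n(w),\partial U_n)\geq\tfrac14(1-|w|^2)|\varphi_n'(w)|
\geq c(1-|w|)^2.
$$
Each boundary point of $U_n$ has an interior tangent disk of radius
$\frac12$. Hopf's barrier, applied to the Green's function, then
gives $\log(1/|w|)\geq c\dist(\varphi_n(w),\partial U_n)$. Hence
$|\varphi_n'|\leq C$. Now $z^d\Psi_n$ is holomorphic in $U_n$ and
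bounded by $C/\dist(z,\partial U_n)$. So
$s_n=\log|(z^d\Psi_n)\circ\varphi_n|$ is subharmonic and at most
$C-2\log(1-|w|)$. Its mean over a suitable fixed circle
$|w|=r_0<\frac14$ is bounded below, and circular means increase with
the radius. Therefore $s_n$ is bounded in $L^1(r_0<|w|<1)$. Together
with $|\varphi_n'|\leq C$, this proves \eqref{logint}.

We now argue as in Levinson's theorem on normal families \cite{Lev}.
By \eqref{prod}--\eqref{logint}, the functions
$$
\log^+|\Phi_n|\leq C+7\log\frac1{d_n}+\log^+\frac1{|\Psi_n|}
$$
are bounded in $L^1(|\Im\zeta|<1)$. They are subharmonic off
$\psi_n(J)$. The mean value inequality and the maximum principle
show that the $\Phi_n$ are locally uniformly bounded on the sphere
minus $J$. Passing to a subsequence, $\Phi_n\to\Phi$ there,
$P_n\to P$, and $\Phi\Psi+P=0$ off the real axis.

If $\Phi\not\equiv0$, then $\Psi=-P/\Phi$ is meromorphic across $I$.
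So $\sigma_*$ vanishes on $I$ outside a discrete set, which is
impossible because it is absolutely continuous and
$\sigma_*(I)\neq0$. Hence $\Phi\equiv0$ and $P=0$. This contradicts
\eqref{norm}.
\end{proof}

To integrate this infinitesimal deformation we must choose $u$ as a
smooth function of $a$ and $\sigma$, with some control of its
derivative. We use Tikhonov regularization. Let
$D=\lceil N^{2/3}\rceil$, and let $\mathcal T$ be the space of real
trigonometric polynomials of degree at most $2D$, with the $L^2$
norm. Let $\mathcal T_*$ be the open set of
$\sigma\in\mathcal T\cap\mathcal N$ of total variation less than
$6$.

\begin{prop}\label{PFlow}
Let $0<\eps<\min(1,\eps_0/C_1)$ and $|\tau'-\tau|<\eps_0$. There is
a smooth map $(s,\sigma)\mapsto a$ from $[0,\eps]\times\mathcal T_*$
to $H^6$ such that $\|a\|_{H^6}\leq C_1s$ and
\begin{equation}\label{cancel}
\|B(a;\sigma,\tau')\|_{H^2(J)}+\Big|\int a\,d\sigma+is\Big|
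\leq\frac{Cs}{\sqrt\eps\,N}.
\end{equation}
For each $l$, the derivative $\partial_\sigma a$ multiplies real
$l$-dimensional volumes by at most $CN^{2l}e^{C\sqrt\eps\,sN}$. The
constant $C$ does not depend on $\eps$, $l$, or $N$.
\end{prop}

\begin{proof}
Let $\LL:H^6\to H^2(J)\oplus\mathbb C$ be given by
$\LL u=(Lu|_J,\int u\,d\sigma)$. Put $\mathbf e=(0,-i)$,
$\vartheta=1/(\sqrt\eps N)$, and
$$
X(a,\sigma)=(\LL^*\LL+\vartheta^2)^{-1}\LL^*\mathbf e.
$$
This vector minimizes $\|\LL u-\mathbf e\|^2+\vartheta^2\|u\|^2$.
Comparison with $-i$ times the function from Lemma~\ref{LKey} gives
\begin{equation}\label{ridge}
\|X\|_{H^6}\leq C_1,\qquad\|\LL X-\mathbf e\|\leq C_1\vartheta.
\end{equation}
Since $H^4\subset C^3$, we have
$\|d\LL\|\leq C(\|da\|_{H^4}+\|d\sigma\|_{L^2})$. Also
$$
dX=(\LL^*\LL+\vartheta^2)^{-1}
\big[(d\LL)^*(\mathbf e-\LL X)-\LL^*(d\LL)X\big].
$$
Using \eqref{ridge} and
$\|(\LL^*\LL+\vartheta^2)^{-1}\LL^*\|\leq1/\vartheta$, we find
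\begin{equation}\label{dX}
\|dX\|_{H^6}\leq C\vartheta^{-1}\big(\|da\|_{H^4}+\|d\sigma\|_{L^2}\big).
\end{equation}
Let $a$ solve $\partial_sa=X(a,\sigma)$ with $a=0$ at $s=0$. The
solution exists on $[0,\eps]$, and integrating \eqref{ridge} gives
$\|a\|_{H^6}\leq C_1s$ and \eqref{cancel}.

Regard $H^6\oplus\mathcal T$ as a real Hilbert space with squared
norm $\|a\|_{H^6}^2+N^4\|\sigma\|_{L^2}^2$. The embedding
$H^6\subset H^4$ is trace class and $\dim\mathcal T=O(N)$. So by
\eqref{dX} the derivative of the vector field $(X,0)$ has trace norm
at most $C/\vartheta+C$. The trace norm bounds the logarithmic
derivative of $l$-dimensional volumes along the flow, for every $l$.
Projecting onto $H^6$ and undoing the scaling gives the last claim.
\end{proof}

The formulae for $Z$ and $Y$ make sense for complex configurations.
The following lemma says how to move the $y_j$ so that they hardly
change.

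\begin{lemma}\label{LWall}
For $r>0$ there is $\delta_0>0$ such that the following holds for
large $N$. Let $\omega$ obey \eqref{T2} and \eqref{T3} with
$\delta\leq\delta_0$, and let $\|a\|_{H^6}\leq\delta_0$. Let
$b_j\in\mathbb C$ satisfy $|b_j|\leq\delta_0$, with $b_j=0$ if
$y_j\leq r$, and
$$
\Big|b_j-\int Q_a(\theta_j,\cdot)\,d\varrho_N\Big|\leq\frac{\delta_0}N
\qquad\text{if }y_j\geq\lambda(\theta_j)-r.
$$
Then the values $Z'$ and $Y'$ at $(\psi(\theta_j),y_j+b_j)_j$ obey
$|Z'-Z|\leq1$ and $|Y'/Y-1|\leq\frac12$.
\end{lemma}

\begin{proof}
The terms of $Z$ that change have modulus at most
$e^{-(r-\delta_0)N}$, both before and after. The $j$th term of $Y$
is multiplied by
$$
\exp\Big(Nb_j-N\int Q_a(\theta_j,\cdot)\,d\varrho_N
+Q_a(\theta_j,\theta_j)\Big).
$$
If $y_j\geq\lambda(\theta_j)-r$, this factor is $1+O(\delta_0)$.
Otherwise it is at most $e^{C\delta_0N}$ in modulus, while the term
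itself is at most $Ye^{-(r-2\delta_0)N}$.
\end{proof}

\section{The Finite Case: Proof of Theorem~\ref{TFin}}\label{ProofF}

By compactness, it suffices to fix $x_0,x_1$ as in
Section~\ref{Deform} and to find $\delta,c,N_0$ that work when
$|m_i/N-x_i|<\delta$. By complex conjugation we may assume that the
common charge is $q\geq1$. Write $t_0=0$ and $t_1=t$.

\medskip
\noindent\emph{Step 1: The contour.} Choose
$\phi\in C_c^\infty(I')$ equal to $1$ near $\bar I$. For small
$r>0$, the bands $\Sigma_i=\{|y-h_i(\theta)|\leq r\}$ lie in
$\{r<y<\lambda(\theta)-r\}$ and are disjoint over $\overline{I'}$.
We can therefore fix smooth real functions $\chi_0,\chi_1,\chi_2$ on
$\T\times\R$ with the following values:
$$
\begin{array}{c|cccc}
 &\ y\leq r\ &\ \Sigma_0\ &\ \Sigma_1\ &\ y\geq\lambda(\theta)-r\\ \hline
\chi_0&0&1&1&0\\
\chi_1&0&0&\phi(\theta)&0\\
\chi_2&0&0&0&1
\end{array}
$$
Let $\gamma$ be given by Lemma~\ref{LFreeze} for this $r$ and both
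curves. We will choose $\eps$ small, then $\delta$ small, then $N$
large. Constants $C$ are independent of $\eps$, $\delta$, $N$, and
the monomials. We write $o(1)$ for quantities that tend to zero as
$\delta\to0$ and $N\to\infty$, uniformly on $\Omega_\delta$.

Let $\kappa_0,\kappa_1,\kappa_2\in\mathcal T$ be the de la Vall\'ee
Poussin means of
$$
N^{-1}\langle[A]\rangle_{m_0,0},\qquad
N^{-1}\langle[A]\rangle_{m_1,t},\qquad\varrho_N.
$$
Taking this mean preserves the Fourier coefficients with
$|k|\leq D$, does not increase the others, and at most triples the
total variation. So
\begin{equation}\label{trunc}
\|N\kappa_i-\langle[A]\rangle_{m_i,t_i}\|_{-2}\leq C\quad(i=0,1),
\qquad N\|\kappa_2-\varrho_N\|_{-2}\leq C.
\end{equation}
By \eqref{mean}, $\sigma=\kappa_1-\kappa_0$ belongs to
$\mathcal T_*$ for all $\omega\in\Omega_\delta$.

We also need a cutoff. The set $\Omega_\delta$ is defined by
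$N+O(1/\delta)$ inequalities of the form $|\Xi(\omega)|<\delta$,
where \eqref{T2} is divided by $N$. In those coming from
\eqref{T3}, replace $G*\varrho$ by a smooth function within
$\delta/8$ of it. Let $\eta(\omega)=\prod_\Xi\chi(\Xi/\delta)$, where
$0\leq\chi\leq1$ is smooth, equals $1$ on $[-\frac14,\frac14]$, and
vanishes outside $[-\frac12,\frac12]$. Then $\eta$ is smooth, has
compact support in $\Omega_\delta$, and equals $1$ on
$\Omega_{\delta/8}$.

For $\omega\in\Omega_\delta$ put $s=\eps\eta(\omega)$. Let $a$ be
given by Proposition~\ref{PFlow} at $(s,\sigma(\omega))$, with
$\tau'=t/N$, and let
$$
b(\theta,y)=\chi_0\,B(a;\kappa_0,0)+\chi_1\,B(a;\sigma,t/N)
+\chi_2\,B(a;\kappa_2,0).
$$
Thus $\|a\|_{H^6}+\|b\|_{C^2}\leq Cs$. The new contour is
$$
S(\omega)=\big(\theta_j+a(\theta_j),\,y_j+b(\theta_j,y_j)\big)_{j=1}^N,
$$
with $S(\omega)=\omega$ outside $\Omega_\delta$.

By \eqref{sol} and \eqref{dens}, both
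$\mathcal F=F_1(m_1,t)\overline{F_0(m_0,0)}$ and $p_N$ extend
holomorphically to the set of complex configurations at which the
$e^{i\theta_j}$ are distinct, $\Re Y>0$, and $Z_{m,t_i}\neq0$ for
$|m-m_i|\leq R+1$. Steps 2 and 3 will show that $S(\omega)$ lies in
this set. They apply equally with any $s\in[0,\eps\eta(\omega)]$.
Hence $S$ is homotopic to the identity within this set, through maps
that agree with the identity off the support of $\eta$. A
holomorphic form of top degree is closed, so Stokes' theorem gives
\begin{equation}\label{Stokes}
\Ex_N\mathcal F=\int\mathcal F(S(\omega))\,p_N(S(\omega))\,
\det S'(\omega)\,d\omega.
\end{equation}

\medskip
\noindent\emph{Step 2: The observable.} Fix $i\in\{0,1\}$ and $m$
with $|m-m_i|\leq R+1$. Let
$\langle\cdot\rangle=\langle\cdot\rangle_{m,t_i}$ be the average at
the real configuration $\omega$, and let $\Delta=[A]-N\kappa_i$. By
\eqref{trunc} and parts (1) and (2) of Lemma~\ref{LDet},
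\begin{equation}\label{subG}
\big\langle\exp\big(\tfrac12c_*\|\Delta\|_{-2}^2\big)\big\rangle\leq C.
\end{equation}
When $\omega$ is replaced by $S(\omega)$, the change in $H_{t_i}(A)$
is, up to a term independent of $A$,
\begin{multline*}
N\sum_{j\in A}\Big(B(a;\kappa_i,t_i/N)(\theta_j)-b(\theta_j,y_j)\Big)\\
-\frac12\sum_{j\in A}Q_a(\theta_j,\theta_j)
+\frac12\iint Q_a\,d\Delta\,d\Delta.
\end{multline*}
Each term of the first sum is $O(\eps)$. If
$(\theta_j,y_j)\in\Sigma_i$, it is the value at $\theta_j$ of $B_i$,
where $B_0=0$ and $B_1=(1-\phi)B(a;\sigma,t/N)$. Since $1-\phi$ is
supported in $J$, \eqref{cancel} shows that
$$
e(\theta)=NB_i(\theta)-\tfrac12Q_a(\theta,\theta)
\quad\text{satisfies}\quad\|e\|_{H^2}\leq C\sqrt\eps.
$$
Outside $\Sigma_i$, the set $A$ differs from a fixed set only by its
defects. So the change in $H_{t_i}(A)$ is a constant plus
$$
E(A)=\int e\,d\Delta+\frac12\iint Q_a\,d\Delta\,d\Delta
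+O\big(\eps N\dfc(A)\big).
$$
It follows that
$$
|E(A)|+\Big|\int a\,d\Delta\Big|\leq
K(A):=C\sqrt\eps\,\big(1+\|\Delta\|_{-2}^2\big)+C\eps N\dfc(A).
$$
If $\eps$ is small compared with $\gamma$, then
Lemma~\ref{LFreeze}, Lemma~\ref{LDet}(3) for each of the two kinds
of defects, and the Cauchy-Schwarz inequality give
$\langle e^{2C\eps N\dfc(A)}\rangle\to1$ as $N\to\infty$. With
\eqref{subG}, we conclude that $\langle e^K\rangle\leq\frac32$ for
small $\eps$ and large $N$.

In particular $|\langle e^E\rangle-1|\leq\frac12$, so $Z_{m,t_i}$
does not vanish at $S(\omega)$. Moreover
$\sum_Aa(\theta_j)=N\int a\,d\kappa_i+\int a\,d\Delta$. Hence the
extensions \eqref{sol} of $\alpha_{m-1}(t_i)$ and
$\bar\alpha_{m-1}(t_i)$ are bounded at $S(\omega)$ by
$$
3\exp\Big(N\Im\int a\,d\kappa_i\Big)\quad\text{and}\quad
3\exp\Big(-N\Im\int a\,d\kappa_i\Big),
$$
respectively. By \eqref{cancel}, $\Im\int a\,d\sigma\leq-s/2$ for
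large $N$. As $q\geq1$, we obtain
\begin{equation}\label{gain}
|\mathcal F(S(\omega))|\leq3^{\deg F_0+\deg F_1}
e^{qN\Im\int a\,d\sigma}\leq3^{\deg F_0+\deg F_1}e^{-sN/2}.
\end{equation}

\medskip
\noindent\emph{Step 3: The density.} By \eqref{trunc},
Lemma~\ref{LWall} applies to $S(\omega)$. So $\Re Y>0$ there, and
$|e^{-Z}Y^{-\nu}|$ changes by a bounded factor. Let $M$ be the
Jacobian matrix of $S$ computed with the functions $a$ and $b$ held
fixed. It is a direct sum of triangular $2\times2$ blocks with
diagonal entries $1+a'$ and $1+\partial_yb$. Thus
$$
\log\frac{|p_N(S(\omega))\det M|}{p_N(\omega)}
\leq N\Re\int(a'-W'a+\partial_yb)\,d\pi_N+Cs^2N+C.
$$
The integrand is $O(s)$ in $C^1$, so replacing $\pi_N$ by $\pi$
changes the integral by $o(1)s$. Integrating in $y$ gives
$\int\partial_yb\,d\pi=\int B(a;\kappa_2,0)\,g\,d\theta$, which
differs from the double integral in \eqref{loop} by
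$O(s^2)+o(1)s$. So \eqref{loop} removes the linear term, and
\begin{equation}\label{cost}
|p_N(S(\omega))\det M|\leq C\,p_N(\omega)\,e^{(C\eps+o(1))sN}.
\end{equation}

\medskip
\noindent\emph{Step 4: The Jacobian.} The functions $a$ and $b$
depend on $\omega$ only through the vector
$\mathbf k=(\eta,\sigma,\kappa_0,\kappa_2)\in\R\oplus\mathcal T^3$,
of dimension $D'=O(D)$. Hence $S'=M+U\mathbf k'$, where $U$ is the
derivative of $S$ with respect to $\mathbf k$, and
$$
\det S'=\det M\cdot\det(1+\mathbf k'M^{-1}U).
$$
The last determinant has size $D'$.

Call a tangent vector admissible if its $y$-components are bounded
and its $\theta$-components are $u(\theta_j)$ with $u$ bounded in
$C^1$. The derivative of $G(\theta_j-\theta_k)$ along such a vector
is bounded, however close the two points are. So the derivatives of
$H_{t_i}(A)$, $\log Z$, $\log Y$, and all the $\Xi$ are polynomially
bounded in $N$. Therefore the derivative of $\mathbf k$ is at most
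$N^C$ for large $N$. Unit variations of $a\in H^6$, or of the
measures that appear explicitly in $b$, move $S$ by admissible
vectors, and $M^{-1}$ preserves admissibility. Since
$\|\partial_sa\|_{H^6}\leq C_1$ by \eqref{ridge}, we can write
$$
1+\mathbf k'M^{-1}U=\Lambda_0+\Lambda_1\circ\partial_\sigma a,
\qquad\|\Lambda_0\|,\|\Lambda_1\|\leq N^C,
$$
with $\Lambda_1:H^6\to\mathbb C^{D'}$. Expand the determinant
multilinearly in its columns. Each of the at most $2^{D'}$ terms is
an alternating form of norm at most $N^{CD'}$, evaluated on the
images under $\partial_\sigma a$ of some orthonormal vectors. The
volume bound in Proposition~\ref{PFlow} gives
\begin{equation}\label{jac}
|\det S'|\leq|\det M|\,N^{CD}e^{C\sqrt\eps\,sN}.
\end{equation}

\medskip
\noindent\emph{Step 5: Conclusion.} For small $\eps$ and $\delta$
and large $N$, the exponentials in \eqref{gain}, \eqref{cost}, and
\eqref{jac} multiply to at most $e^{-sN/4}$. Recall that $s=\eps$ on
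$\Omega_{\delta/8}$ and $s\geq0$ elsewhere. So \eqref{Stokes}
gives
$$
|\Ex_N\mathcal F|\leq C\,3^{\deg F_0+\deg F_1}N^{CD}
\Big(e^{-\eps N/4}+\Prob_N(\omega\notin\Omega_{\delta/8})\Big).
$$
Both terms in the parentheses are exponentially small, and
$D\log N=o(N)$. This proves Theorem~\ref{TFin}.\qed

\section{The Infinite Case}\label{Infinite}

\begin{proof}[Proof of Theorem~\ref{TInf}]
The rotation $\alpha\mapsto e^{i\phi}\alpha$ preserves $\Prob$ and
commutes with the flow. So $\Ex F_1(n,t)=0$, and the correlation
vanishes unless the two charges agree. Note also that a monomial is
bounded by $1$, and that its Lipschitz constant in the supremum norm
is at most its degree.

Let $|n|\geq C_2(1+|t|)$, with $C_2$ large. By \eqref{speed},
$F_1(n,t)$ is within $C(\deg F_1)e^{-c|n|}$ of a bounded function of
the initial data within distance $|n|/2$ of $n$. The claim then
follows from property (G1) in Appendix~\ref{Back}.

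Now let $|n|<C_2(1+|t|)$. We may assume that $|t|$ is large. Fix a
small $\tau_1\in(0,\tau_0]$ and put
$$
N=\lfloor|t|/\tau_1\rfloor,\qquad m_0=\lfloor N/2\rfloor,
\qquad m_1=m_0+n.
$$
Then $m_1\in[N/4,3N/4]$. Translate the infinite system by $m_0$. In
both the finite and the infinite system, \eqref{speed} shows that
$F_1(m_1,t)$ is within $C(\deg F_1)e^{-cN}$ of its value for the
infinite system with the initial data set to zero outside
$[N/8,7N/8]$. By (G1), the laws of the data on this interval under
$\Prob$ and $\Prob_N$ differ by $O(e^{-cN})$. It remains to apply
Theorem~\ref{TFin} with $\tau=\pm\tau_1$.
\end{proof}

\begin{proof}[Proof of the corollaries]
By the theorems of Jackson and of Bernstein and Walsh, the functions
in Corollary~\ref{CSmooth} can be approximated on the closed
polydisk by polynomials in $\alpha,\bar\alpha$ of degree $p$, with
errors $O(p^{-k})$ and $O(e^{-cp})$, respectively. Removing the
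terms of charge zero from the approximation to $F_1$ at most doubles
its error. These polynomials are uniformly bounded on the polydisk,
so their coefficients have absolute sum at most $C^p$. Apply
Theorem~\ref{TInf} with $p$ a small multiple of $|n|+|t|$.

Corollary~\ref{CSpec} follows from \eqref{goal} by taking Fourier
transforms. The spectral density is analytic and has positive
integral, so its zeros are isolated.
\end{proof}

\appendix

\section{Proposition~\ref{PLLN}: The Full Proof}\label{Comp}

We will use the following diagonal argument. Suppose we are given
countably many exponentially likely conditions, and events $E_N$
whose probabilities are not exponentially small. Then, along a
subsequence, one can choose $\omega_N\in E_N$ so that each condition
holds for all large $N$.

\medskip
\noindent\emph{Step 1: An upper bound on the density of points.} By
(G2) of Appendix~\ref{Back}, each Fourier coefficient of $\varrho_N$
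is exponentially likely to be within $\delta$ of that of $\varrho$.
Since $Z$ has a gamma distribution and $\log(ZY)=-\sum\log\rho_j^2$,
(G2) also gives \eqref{T2}. As $G\leq\log4$, it is then
exponentially likely that all points lie in
$\mathcal B=\T\times[-1,\ell+2]$.

Adding an atom to a measure increases $Z$ and multiplies $Y$ by at
least $\frac14$. So it multiplies $e^{-\sum W}e^{-Z}Y^{-\nu}$ by at
most a constant; for a single atom this expression is bounded. Also
$\mathcal Z_{k-1}\leq C\mathcal Z_k$ for all $k\geq1$, with
$\mathcal Z_0=1$, because adding a site changes $\Tr W(\C)$ by a
bounded amount. It follows from \eqref{dens} that, for all $k$, the
$k$-point correlation function of the points $(\theta_j,y_j)$ is at
most $(C_0N)^k$. Expanding the product, we get
$$
\Ex_N\prod_j\big(1+\phi(\theta_j,y_j)\big)\leq
\exp\Big(C_0N\int\phi\,d\theta\,dy\Big)\qquad\text{for }\phi\geq0.
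$$
Hence $\pi_N(O)\leq2C_0|O|+\delta$ is exponentially likely for each
open rectangle $O$. In particular $\varrho$ is bounded, and so
$\lambda$ is continuous.

Let $0<r<1$ and $\phi_r(\theta)=((r/|\theta|)^{1/2}-1)_+$, so that
$\int\phi_r=2r$. With $j$ and $k$ running over the points in
$\mathcal B$, the same expansion gives
$$
\Ex_N\sum_j\prod_{k\neq j}\big(1+\phi_r(\theta_j-\theta_k)\big)
\leq CNe^{CrN}.
$$
By Markov's inequality, it is exponentially likely that
$$
\max_j\sum_{k\neq j}\log^+\frac r{|\theta_j-\theta_k|}\leq4CrN.
$$
The function $G(\theta)+2\log^+(r/|\theta|)$ is continuous, and it
tends to $G$ in $L^1$ as $r\to0$. With the convergence of
$\varrho_N$, this proves \eqref{T3}.

Conditions \eqref{T2} and \eqref{T3} imply
$-\delta<y_j<\lambda(\theta_j)+2\delta$. So along any sequence on
which all the above conditions eventually hold (with rational
parameters), each weak limit $\pi'$ of $\pi_N$ has marginal
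$\varrho$ and obeys
\begin{equation}\label{dom}
d\pi'\leq2C_0\,1_\RR\,d\theta\,dy.
\end{equation}

\medskip
\noindent\emph{Step 2: Positivity of $\lambda$.} By \eqref{dom}, we
can write $\varrho=g\lambda$ with $0\leq g\leq2C_0$. Let
$M=4\pi C_0$ and $\lambda_0=\min\lambda$. From \eqref{DG},
$$
(|\partial|+M)\lambda=1+(M-2\pi g)\lambda\geq1+M\min(\lambda_0,0).
$$
The operator $(|\partial|+M)^{-1}$ is a positive superposition of
Poisson kernels. Therefore
$\lambda_0\geq1/M+\min(\lambda_0,0)$, which forces
$\lambda_0\geq1/M$.

\medskip
\noindent\emph{Step 3: Identifying the limit.} We use a real change
of variables, as in the derivation of loop equations \cite{Joh}. Let
$a\in C^\infty(\T)$ and $u\in C_c^\infty(\RR)$ be real. Let $\chi$
be a smooth real function, equal to $0$ for $y\leq r$ and to $1$ for
$y\geq\lambda(\theta)-r$, where $r=\lambda_0/3$. For small real $s$,
put
$$
b(\theta,y)=su(\theta,y)+\chi(\theta,y)\int Q_{sa}(\theta,\cdot)\,d\varrho_N
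$$
and $\omega'=(\theta_j+sa(\theta_j),y_j+b(\theta_j,y_j))_j$. The
measure $\varrho_N$ does not depend on the $y_j$. So
$\omega\mapsto\omega'$ is a diffeomorphism with Jacobian
$\mathcal J=\prod_j(1+sa')(1+\partial_yb)$, evaluated at the points
of $\omega$. The ratio $p_N(\omega')\mathcal J/p_N(\omega)$ has mean
one, so it is exponentially likely to be at most $e^{\delta N}$. By
Lemma~\ref{LWall}, whose proof uses only \eqref{T2} and \eqref{T3},
it is exponentially likely that
$$
\int\Big[\log(1+sa')-W(\theta+sa)+W(\theta)
+\log(1+\partial_yb)\Big]d\pi_N\leq2\delta.
$$
Add these conditions to those of Step 1, for rational $\delta$ and
$s$, and for $a$ and $u$ in countable $C^1$-dense sets containing
$0$. For any limit $\pi'$, the corresponding integral is then
nonpositive for both signs of $s$, and it vanishes at $s=0$. Hence
its derivative vanishes there:
$$
\int\Big[a'-W'a+\partial_yu+\partial_y\chi\int
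\big(a(\theta)-a(\theta')\big)\cot\tfrac{\theta-\theta'}2\,
d\varrho(\theta')\Big]d\pi'=0.
$$
Taking $a=0$ shows that the density of $\pi'$ in $\RR$ does not
depend on $y$. Its marginal is $\varrho$, so $\pi'=\pi$. By the
diagonal argument, \eqref{T1} is exponentially likely. Taking $u=0$
gives \eqref{loop}, which extends to all complex $a\in C^1$ by
linearity and density.\qed

\section{Background: CMV Matrices and Gibbs Measures}\label{Back}

For the theory of orthogonal polynomials on the unit circle we refer
to \cite{Simon}. Let
$\Theta_j=\big[\begin{smallmatrix}\bar\alpha_j&\rho_j\\
\rho_j&-\alpha_j\end{smallmatrix}\big]$ act on the coordinates $j$
and $j+1$. The extended CMV matrix is
$$
\E=\Big(\bigoplus_{j\text{ even}}\Theta_j\Big)
\Big(\bigoplus_{j\text{ odd}}\Theta_j\Big).
$$
If $\alpha_{-1}=-1$ and $\alpha_{N-1}=e^{i\phi}$, the coordinates
$0,\ldots,N-1$ decouple, and the corresponding block is $\C$. Its
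spectral measure for the first basis vector is
$\mu=\sum_{j=1}^N\mu_j\delta_{e^{i\theta_j}}$. This gives a
bijection onto the probability measures with $N$ atoms. We use three
facts about it.

First, the Lax pairs of \cite{N} imply that the flow generated by
$\Tr f(\C)$ fixes the $\theta_j$, while
\begin{equation}\label{evol}
\mu_j(t)=\frac{\mu_j(0)e^{-tf'(\theta_j)}}
{\sum_k\mu_k(0)e^{-tf'(\theta_k)}};
\end{equation}
see \cite[Section~6]{KN2}. Second, the monic orthogonal polynomials
of $\mu(t)$ obey $\Phi_m(0)=-\bar\alpha_{m-1}$ and
$\|\Phi_m\|^2=\prod_{j<m}\rho_j^2$. In the notation of
Section~\ref{Spectral}, Heine's formulae read
\begin{equation}\label{Heine}
\Phi_m(z)=\Big\langle\prod_{j\in A}(z-e^{i\theta_j})\Big\rangle_{m,t},
\qquad\|\Phi_m\|^2=\frac{Z_{m+1,t}}{Z_{m,t}Z_{1,t}}.
\end{equation}
Third, the Jacobian of the bijection was computed in \cite{KN1}:
\begin{equation}\label{Jac}
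2^{N-1}d\phi\prod_{j=0}^{N-2}\frac{d^2\alpha_j}{\rho_j^2}
=\frac{d\theta_1\cdots d\theta_N}{N!}\,
\frac{d\mu_1\cdots d\mu_{N-1}}{\mu_1\cdots\mu_N}.
\end{equation}

The diagonal entry $(\E^k)_{jj}$ is a polynomial in the $\alpha_l$
and $\bar\alpha_l$ with $|l-j|\leq2|k|$. It is covariant under
shifts and invariant under $\alpha\mapsto e^{i\phi}\alpha$, and it
equals $(\C^k)_{jj}$ away from the ends of the chain. So
\eqref{flow} is a polynomial vector field of finite range. As
$\frac d{dt}\rho_n^2=O(\rho_n^2)$, it has a unique global solution
in $\mathbb D^\Z$. Suppose that two solutions, finite or infinite,
satisfy the same equations with the same data at all sites within
distance $p$ of $n$. Iterating the integral equation $k\sim cp$
times bounds their difference at $n$ by $2(C|t|)^k/k!$. Thus
\begin{equation}\label{speed}
|\alpha_n(t)-\tilde\alpha_n(t)|\leq Ce^{C|t|-cp}.
\end{equation}

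Finally, \eqref{GGE} and \eqref{PN} are one-dimensional Gibbs
measures with a bounded interaction of finite range; see
\cite{Geo}. When the sites are grouped into blocks, they become
Markov chains whose transition densities, relative to the product
measure, are uniformly bounded above and below. So $\Prob$ is
unique, and the following standard facts hold.
\begin{itemize}
\item[(G1)] Under $\Prob$, two functions bounded by $1$ that depend
on half-lines at distance $p$ have covariance $O(e^{-cp})$. The
marginals of $\Prob$ and $\Prob_N$ on $[p,N-p]$ differ by
$O(e^{-cp})$ in total variation.
\item[(G2)] Under $\Prob_N$, the spatial average of a fixed bounded
local function, or of $\log\rho_j^2$, is exponentially likely to be
within $\delta$ of its $\Prob$-mean.
\end{itemize}
Indeed, (G1) is Doeblin's theorem. For bounded functions, (G2)
follows from it and Azuma's inequality along sparse arithmetic
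progressions. The logarithm is handled by truncation, since the
conditional probability of $\rho_j^2<s$ given all other sites is at
most $Cs^\nu$. The measure $\Prob$ is invariant under \eqref{flow}.
For periodic chains this follows from Liouville's theorem and the
conservation laws of \cite{N}, and \eqref{speed} allows one to pass
to the limit.

\end{document}
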